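\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbf P}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\e}{\mathrm e}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Nm}{\operatorname{N}}

\begin{document}

\title[Quantum unique ergodicity for hyperbolic maps]
{Quantum unique ergodicity for hyperbolic maps of irrational symplectic tori}
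\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantized map satisfies {\em quantum unique ergodicity} (QUE) if its
eigenfunctions equidistribute in the semiclassical limit without any
exceptional subsequence. The known examples on the torus are classically
uniquely ergodic and have zero entropy. For Arnold's cat map QUE is false.

We prove QUE for a class of Anosov maps. Let $A$ be any hyperbolic symplectic
automorphism of a torus of dimension $2d\geq 6$, with irreducible
characteristic polynomial. It preserves a $d$-dimensional family of constant
symplectic forms, which we quantize by rational approximation. For almost
every form in the family, {\em all} eigenfunctions equidistribute as Planck's
constant tends to zero through {\em all} its values. No Hecke symmetry is
assumed, and Egorov's theorem holds exactly. The main step is a square-root
bound for the number of exceptional quantizations. For the usual cat map it
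shows that $O(X^{1/2+\epsilon})$ inverse Planck constants up to $X$ are
exceptional, where previously they were known to have density zero.

We also obtain a rate of convergence, and equidistribution of quasimodes of
width $o(1/\log N)$. This width is optimal, and QUE fails for a dense
$G_\delta$ set of symplectic forms.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about the quantization of a chaotic system is whether its
stationary states must all spread out uniformly over phase space as Planck's
constant tends to zero.

For the Laplacian on a compact manifold with ergodic geodesic flow, the
theorem of Schnirelman, Zelditch and Colin de Verdi\`ere
\cite{Sch,Zel,CdV} gives equidistribution along a subsequence of density one.
Rudnick and Sarnak \cite{RS} conjectured that in negative curvature no
subsequence has to be removed, a property called {\em quantum unique
ergodicity} (QUE). Lindenstrauss \cite{Lin} proved this for Hecke
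eigenfunctions on compact arithmetic surfaces.

The same question can be asked for a symplectic map of the torus $\TT^{2d}$.
Its quantization assigns to each inverse Planck constant $N$ a
finite-dimensional Hilbert space $\HH_N$, observables $\Op_N(f)$ and a unitary
propagator $U_N$. Here QUE means that
\begin{equation}\label{que}
\langle \Op_N(f)\psi_N,\psi_N\rangle\to\int_{\TT^{2d}}f(x)\,dx,
\qquad N\to\infty,
\end{equation}
for every smooth $f$ and every choice of normalized eigenfunctions $\psi_N$ of
$U_N$. The first examples were the irrational skew translations of Marklof and
Rudnick \cite{MR}, who quantized them by replacing the irrational parameter
$\alpha$ by an approximant $a/N$; see also \cite{Ros}. These maps have only
one invariant probability measure, so that QUE follows from Egorov's theorem.
A hyperbolic map has a vast supply of invariant measures, and all but one have
to be excluded for a quantum-mechanical reason.

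For the hyperbolic automorphisms (``cat maps'') of $\TT^2$, quantized by
Hannay and Berry \cite{HB}, QUE was disproved by Faure, Nonnenmacher and
De~Bi\`evre \cite{FND}. Kelmer \cite{Kel} disproved it in higher dimensions
when there is an invariant rational isotropic subspace. The positive results
restrict either the eigenfunctions or the values of $N$. Hecke eigenfunctions
equidistribute when there is no such subspace \cite{KR00,Kel}. Kurlberg and
Rudnick \cite{KR01} proved \eqref{que} on $\TT^2$ along a set of $N$ of
density one. Bourgain \cite{Bou} obtained a polynomial rate along such a set,
and Kurlberg, Ostafe, Rudnick and Shparlinski \cite{KORS} extended the density
one theorem to higher dimensions. Powers of a suitable prime are treated in
\cite{BS}. Without either restriction, one has entropy bounds \cite{Riv} and
full support \cite{DJ,Kim} for the limit measures.

In this paper we show that hyperbolic automorphisms also carry an irrational
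parameter, and that for almost every value of it both restrictions can be
dropped. The parameter is the symplectic form. Throughout we fix
$$
A\in\Sp(2d,\ZZ)\quad\text{hyperbolic, with irreducible characteristic
polynomial.}
$$
The constant two-forms preserved by $A$ make up the space
$$
\VV=\{\omega\in M_{2d}(\RR):\ \omega^T=-\omega,\ A^T\omega A=\omega\},
$$
which has dimension $d$. Almost every $\omega\in\VV$ is non-degenerate. It then
turns $\TT^{2d}$ into a phase space on which $A$ is a symplectic Anosov map,
and whose normalized Liouville measure is Lebesgue measure.

A torus can be quantized at Planck constant $1/N$ only if $N\omega$ is
integral. Following the idea of \cite{MR}, we therefore choose approximants in
the lattice $\VV_\ZZ$ of integer matrices in $\VV$,
\begin{equation}\label{approx}
\Omega_N\in\VV_\ZZ,\qquad \Big\|\omega-\frac{\Omega_N}{N}\Big\|\ll\frac1N ,
\end{equation}
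and quantize $\Omega_N$. The commutators of the observables reproduce the
Poisson bracket of $\omega$, and the propagator satisfies
$U_N^{-1}\Op_N(f)U_N=\Op_N(f\circ A)$ exactly (Sections \ref{sec:qm} and
\ref{sec:quant}). For the standard form $J$ and $\Omega_N=NJ$ this is the usual
quantum cat map. We define the {\em width} of a unit vector $\psi$, relative to
a propagator $U$, by
$$
\delta(\psi)=\min_{|z|=1}\norm{U\psi-z\psi}.
$$

\begin{thm}[QUE for hyperbolic maps]\label{main}
Let $d\geq3$. For almost every $\omega\in\VV$ there is $\gamma>0$ such that for
any approximants \eqref{approx}, any $f\in C^\infty(\TT^{2d})$ and any
normalized eigenfunctions $\psi_N$ of $U_N$,
$$
\langle \Op_N(f)\psi_N,\psi_N\rangle=\int_{\TT^{2d}}f(x)\,dx
+O\big((\log N)^{-\gamma}\big),\qquad N\to\infty .
$$
Moreover \eqref{que} holds for all unit vectors with
$\delta(\psi_N)=o(1/\log N)$. The directions of the excluded $\omega$ form a
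set of Hausdorff dimension at most $d/2$ in the $(d-1)$-dimensional sphere of
$\VV$.
\end{thm}

To our knowledge these are the first hyperbolic maps which, with an exact
Egorov theorem, are shown to satisfy QUE in the full sense of \cite{MR}. The
statement on quasimodes is the analogue of a conjecture for hyperbolic surfaces
\cite[Conjecture 2]{Bro}; see also \cite{BL}.

As an example take three coupled cat maps,
$$
A=\begin{pmatrix}Q&-I\\ I&0\end{pmatrix},\qquad
Q=\begin{pmatrix}4&1&0\\1&4&1\\0&1&5\end{pmatrix}.
$$
The eigenvalues of $Q$ are conjugate cubic irrationals larger than $2$, and
$\det(Q^2-4I)=7\cdot239$ is not a square, so $A$ satisfies our hypotheses. The
invariant forms are
$\left(\begin{smallmatrix}0&g(Q)\\-g(Q)&0\end{smallmatrix}\right)$ with $g$ a
polynomial. Take $g(Q)=I+\alpha_1Q+\alpha_2Q^2$, and approximate $\alpha_i$ by
$a_i/N$ to within $1/N$. Then QUE holds for all $(\alpha_1,\alpha_2)\in\RR^2$
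outside a set of dimension at most $3/2$.

The lattice $\VV_\ZZ$ has about $X^d$ points of norm at most $X$. To prove
Theorem~\ref{main} we need a typical ray to pass near only finitely many bad
ones. Density zero is far too weak for this: one has to save more than a factor
of $X$. We save a square root, in every dimension.

\begin{thm}\label{count}
Let $d\geq1$ and $0<\epsilon<1$. There are $\gamma>0$ and a set
$\EE_\epsilon\subset\VV_\ZZ$ with
$$
\#\{\Omega\in\EE_\epsilon:\ \norm{\Omega}\leq X\}\ll_\epsilon X^{d/2+\epsilon},
\qquad X\geq1,
$$
such that for every $\Omega\in\VV_\ZZ\setminus\EE_\epsilon$, every quantization
of $(A,\Omega)$, every smooth $f$ and every unit vector $\psi$,
$$
\Big|\langle\Op(f)\psi,\psi\rangle-\int_{\TT^{2d}}f\Big|\ll_{f,\epsilon}
(\log\norm\Omega)^{-\gamma}+\big(\delta(\psi)\log\norm\Omega\big)^{\gamma}.
$$
\end{thm}

This is new already for the original model of Hannay and Berry, where it gives
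a power saving in the exceptional set of \cite{KR01}:

\begin{cor}\label{cat}
Let $A\in\SL(2,\ZZ)$ be hyperbolic and $\epsilon>0$. All eigenfunctions of the
quantized cat map equidistribute as $N\to\infty$ outside a set which has
$O(X^{1/2+\epsilon})$ elements up to $X$.
\end{cor}

The arguments of \cite{KR01,Bou,KORS} need the order of $A$ modulo $N$, or
modulo a prime factor of $N$, to be large. Ours uses no information on orders,
and follows the dynamics only for times up to $(\log N)^{1+\epsilon}$. From a
state that is not equidistributed we build a spectral projection which lies in
a {\em commutative} algebra of translation operators. The uncertainty principle
forces the rank of this projection to be at least about the square root of the
dimension. A trace of very high order then shows that $\Omega$ divides
unusually many sums of the numbers $A^t-A^{-t}$ in the field $\QQ[A]$. Each
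non-zero sum has few divisors, so this can happen only for few $\Omega$.

The passage from traces to congruences is due to Kurlberg and Rudnick
\cite{KR01}, and was carried to higher moments in \cite{Bou}. The uncertainty
principle is of the type of Donoho and Stark \cite{DS}, and plays a role like
the one it has in the entropy bound of \cite{AN}. Averaging over moduli by
counting divisors of polynomial expressions is a familiar device; a close
relative is the work of Breuillard and Varj\'u \cite{BV} on random walks modulo
primes. We also mention that Narnhofer and Thirring \cite{NT} proved uniqueness
of the invariant state of the cat map on the irrational rotation algebra for
almost every real angle. That statement gives no information at the rational
parameters which occur here.

In the opposite direction, we show that the width $o(1/\log N)$ cannot be
enlarged for any $\omega$ (Theorem~\ref{lower1}), and that QUE fails for a dense
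$G_\delta$ set of $\omega$ (Theorem~\ref{lower2}). So some set of forms has to
be excluded in Theorem~\ref{main}. Our method does not decide whether a given
form is excluded. In particular it leaves QUE open for the standard form when
$d\geq2$. It also just misses the case $d=2$ of Theorem~\ref{main}
(Remark~\ref{four}).

\section{Quantum mechanics on $\TT^{2d}$}\label{sec:qm}

\subsection{Notation}
Put $e(x)=\e^{2\pi ix}$. Points $x\in\TT^{2d}$ are columns and frequencies
$n\in\ZZ^{2d}$ are rows, so that $e_n(x)=e(nx)$ satisfies $e_n\circ A=e_{nA}$.
We write $|n|$ for the Euclidean length, $\norm{\cdot}$ for Hilbert space and
operator norms, and
$J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. Implied
constants, and the constants $C$, may depend on $A$.

\subsection{Invariant forms}
By irreducibility, $K=\QQ[A]$ is a number field of degree $2d$. For every
non-zero $n\in\QQ^{2d}$ the map $\kappa\mapsto n\kappa$ is a bijection
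$K\to\QQ^{2d}$. The conjugates of $\kappa\in K$ are its eigenvalues, and its
norm is $\det\kappa$. Let $\kappa\mapsto\bar\kappa=J^{-1}\kappa^TJ$ be the
involution of $K$ which sends $A$ to $A^{-1}$. Its fixed field
$F=\QQ[A+A^{-1}]$ has degree $d$. We set
$$
\OO=\ZZ[A+A^{-1}],\qquad y_t=A^t-A^{-t},\qquad u_t=y_t/y_1\qquad(t\in\ZZ).
$$
Since $u_0=0$, $u_1=1$ and $u_{t+1}+u_{t-1}=(A+A^{-1})u_t$, all $u_t$ lie in
$\OO$.

Write a real matrix as $\omega=J\beta$. Then $A^T\omega A=\omega$ if and only
if $\beta$ commutes with $A$, that is $\beta\in K\otimes\RR$. In that case
$\omega^T=-J\bar\beta$. Hence
$$
\VV=J\,(F\otimes\RR)
$$
has dimension $d$, and $\VV_\ZZ\supset J\OO$ is a lattice in it. If
$\Omega=J\beta\in\VV_\ZZ$ is non-zero, then $\beta$ is a non-zero algebraic
integer, and $\Omega$ is invertible.

Fix such an $\Omega$ and put
$$
\Theta(m,n)=n\,\Omega^{-1}m^T,\qquad
R=R_\Omega=\ZZ^{2d}\Omega=\ZZ^{2d}\beta,\qquad D=|\det\Omega|^{1/2}.
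$$
The form $\Theta$ is alternating, and both $\Theta$ and $R$ are $A$-invariant.
The lattice $R$ consists of those $n$ with $\Theta(m,n)\in\ZZ$ for all
$m\in\ZZ^{2d}$. So $e(\Theta(m,n))$ is a perfect pairing on the group
$\ZZ^{2d}/R$, which has order $D^2$.

\begin{lem}\label{isotropic}
For every $m\in\QQ^{2d}$, the form $\Theta$ vanishes on the subspace $mF$.
\end{lem}

\begin{proof}
Invariance gives $\Theta(m\kappa,n)=\Theta(m,n\bar\kappa)$ for $\kappa\in K$.
For $\kappa,\kappa'\in F$ it follows that
$\Theta(m\kappa,m\kappa')=\Theta(m,m\kappa\kappa')$ is symmetric in
$\kappa,\kappa'$. It is also alternating.
\end{proof}

\subsection{Translation operators and the space of states}
Let $\mathcal A$ be the $*$-algebra with a basis of unitaries $T(n)$,
$n\in\ZZ^{2d}$, and product
\begin{equation}\label{weyl}
T(m)T(n)=e\big(\tfrac12\Theta(m,n)\big)\,T(m+n).
\end{equation}
Then $T(n)^*=T(-n)$ and
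\begin{equation}\label{comm}
T(m)T(n)T(m)^{-1}=e(\Theta(m,n))\,T(n).
\end{equation}
The $T(r)$ with $r\in R$ are central. If $r_1,\dots,r_{2d}$ is a basis of $R$,
they span the ring of Laurent polynomials in the $T(r_i)$. The unitary
characters $\chi$ of this ring thus form a torus, with coordinates
$\chi(T(r_i))$. They are the Floquet parameters of \cite{BDB}.

\begin{lem}\label{svn}
For each $\chi$, the quotient of $\mathcal A$ by the relations
$T(r)=\chi(T(r))$, $r\in R$, is the algebra of all operators on a Hilbert space
$\HH$ of dimension $D$. On this space
\begin{equation}\label{trace}
|\tr T(n)|=\begin{cases}D,&n\in R,\\0,&n\notin R.\end{cases}
\end{equation}
\end{lem}

\begin{proof}
The quotient is a twisted group algebra of the finite group $\ZZ^{2d}/R$, hence
a $C^*$-algebra of dimension $D^2$. If $n\notin R$, then by \eqref{comm} some
$T(m)$ conjugates $T(n)$ into a different multiple of itself. Therefore the
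centre is trivial, and $\tr T(n)=0$. For $n\in R$ the operator $T(n)$ is a
scalar of modulus one.
\end{proof}

\subsection{Observables}
For $f\in C^\infty(\TT^{2d})$ we put
$$
\Op(f)=\sum_{n\in\ZZ^{2d}}\widehat f(n)\,T(n).
$$
When $\Omega=\Omega_N$ we attach the subscript $N$ to all these objects. Suppose
that $\Omega_N/N\to\omega$, with $\omega$ non-degenerate. Then
$N\Omega_N^{-1}\to\omega^{-1}$, and \eqref{weyl} gives, in norm,
\begin{align*}
\Op_N(f)\Op_N(g)&=\Op_N(fg)+O(1/N),\\
2\pi iN\,[\Op_N(f),\Op_N(g)]&=\Op_N(\{f,g\})+o(1).
\end{align*}
Here $\{e_m,e_n\}=-4\pi^2(n\omega^{-1}m^T)\,e_{m+n}$ is the Poisson bracket of
$\omega$. So the classical limit is the symplectic torus $(\TT^{2d},\omega)$.

\section{Quantizing hyperbolic maps}\label{sec:quant}

\begin{prop}[Egorov's theorem]\label{egorov}
For every non-zero $\Omega\in\VV_\ZZ$ there are a Floquet parameter $\chi$ and a
unitary operator $U$ on $\HH$ with
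\begin{equation}\label{eg}
U^{-1}T(n)\,U=T(nA),\qquad n\in\ZZ^{2d}.
\end{equation}
Equivalently, $U^{-1}\Op(f)U=\Op(f\circ A)$ for all smooth $f$.
\end{prop}

\begin{proof}
The map $T(n)\mapsto T(nA)$ is an automorphism of $\mathcal A$. It acts on the
torus of Floquet parameters by an affine map, whose linear part is the matrix of
$A$ in a basis of $R$. As $\det(A-I)\neq0$, this map has a fixed point $\chi$.
The automorphism then descends to the matrix algebra of Lemma~\ref{svn}, where
it is inner.
\end{proof}

By a {\em quantization} of $(A,\Omega)$ we mean any pair $(\chi,U)$ satisfying
\eqref{eg}. None of our results depends on which one is chosen.

\subsection{An uncertainty principle}
For $n\in\ZZ^{2d}\setminus\{0\}$ consider the lattice
$$
L=L_n=n\,y_1\OO\subset\ZZ^{2d}.
$$
It has rank $d$ and contains every $ny_t$. By Lemma~\ref{isotropic}, the
operators $T(\ell)$, $\ell\in L$, span a commutative algebra $\mathcal A_L$ on
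$\HH$. One may think of it as an algebra of functions of position. The next lemma
says that its conjugate by a power of $U$ behaves like the functions of
momentum.

\begin{lem}\label{uncertainty}
Let $\Pi\in\mathcal A_L$ be an orthogonal projection, and put
$\Pi_s=U^{-s}\Pi U^s$. Then for $s\geq1$
$$
\norm{\Pi\,\Pi_s}\leq \e^{Cs}\,|n|^d\,\frac{\tr\Pi}{D^{1/2}} .
$$
\end{lem}

\begin{proof}
Let $\bar L$ be the image of $L$ in $\ZZ^{2d}/R$. Write
$\Pi=\sum c(\ell)T(\ell)$, where $\ell$ runs over representatives of $\bar L$.
By \eqref{trace},
$$
|c(\ell)|=\frac1D|\tr(\Pi\,T(-\ell))|\leq\frac{\tr\Pi}D .
$$
Since $\Pi_s=\sum c(\ell)T(\ell A^s)$, another use of \eqref{trace} gives
$$
\norm{\Pi\,\Pi_s}^2\leq\tr(\Pi\,\Pi_s)\leq
\frac{(\tr\Pi)^2}{D}\;\#(\bar L\cap\bar LA^s).
$$

It remains to bound the intersection. As $A^{2s}\neq I$, we have $A^s\notin F$,
so $K=F\oplus FA^s$. Hence the $2d$ vectors
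$$
ny_1(A+A^{-1})^j,\qquad ny_1(A+A^{-1})^jA^s\qquad(0\leq j<d)
$$
are linearly independent. They generate $L+LA^s$, and by Hadamard's inequality
the index $I_s$ of this lattice in $\ZZ^{2d}$ is at most $\e^{2Cs}|n|^{2d}$.
The pairing on $\ZZ^{2d}/R$ is perfect and is trivial on $\bar L$, so
$\#\bar L\leq D$. Therefore
$$
\#(\bar L\cap\bar LA^s)=\frac{(\#\bar L)^2}{\#(\bar L+\bar LA^s)}
\leq\frac{D^2}{D^2/I_s}=I_s ,
$$
and the lemma follows.
\end{proof}

\section{Localized states and congruences}\label{sec:loc}

Let $W,k\geq1$ be integers. The Fej\'er weights
$$
w(t)=\frac{\max(W-|t|,0)}{W^2}
$$
define a probability distribution on $\ZZ$. Let $t_1,\dots,t_{2k}$ be
independent with this distribution, and form the random element
$$
Y=y_{t_1}+\dots+y_{t_{2k}}\in\ZZ[A].
$$
Its law does not depend on $\Omega$. If $nY$ were uniformly distributed in
$\bar L$, it would lie in $R$ with probability about $1/D$. We show that a
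single localized state raises this to nearly $D^{-1/2}$.

\begin{prop}\label{key}
Let $n\neq0$, $0<\eta\leq1$ and $W\geq6/\eta^2$. Suppose that in some
quantization of $(A,\Omega)$ there is a unit vector $\psi$ with
$$
|\langle T(n)\psi,\psi\rangle|\geq\eta,\qquad
\delta(\psi)\leq\frac{\eta^2}{24W}.
$$
Then for all $k\geq1$
$$
\PP(nY\in R_\Omega)\geq
\Big(\frac{\eta^2}4\Big)^{2k}\,\frac{\e^{-C/\eta^2}}{|n|^d\,D^{1/2}} .
$$
\end{prop}

Multiplying $U$ by a scalar, we may assume that
$\norm{U\psi-\psi}=\delta(\psi)$. Then
\begin{equation}\label{drift}
\norm{U^t\psi-\psi}\leq\frac{|t|}{W}\cdot\frac{\eta^2}{24},\qquad t\in\ZZ.
\end{equation}

\subsection{A two-sided time average}
In place of the usual time average of $T(n)$ we use
$$
S=\sum_t w(t)\,T(nA^t)\,T(-nA^{-t}).
$$
The terms $t$ and $-t$ are adjoint to each other, so $S$ is self-adjoint, and
$\norm S\leq1$. By \eqref{weyl} the product $T(nA^t)T(-nA^{-t})$ is $T(ny_t)$
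times a phase. Thus $S\in\mathcal A_L$.

\begin{lem}\label{positive}
Under the hypotheses of Proposition~\ref{key},
$\langle S\psi,\psi\rangle\geq\frac34\eta^2$.
\end{lem}

\begin{proof}
By \eqref{eg},
$$
\langle T(nA^t)T(-nA^{-t})\psi,\psi\rangle
=\langle U^{2t}\,T(n)^*U^{-t}\psi,\ T(n)^*U^{t}\psi\rangle .
$$
Put $v=T(n)^*\psi$. For $|t|<W$ the right side differs from
$\langle U^{2t}v,v\rangle$ by at most $\eta^2/12$, by \eqref{drift}. Now
$$
\sum_tw(t)\langle U^{2t}v,v\rangle=\norm{v'}^2,\qquad
v'=\frac1W\sum_{s=0}^{W-1}U^{2s}v .
$$
Using \eqref{drift} again,
$$
\norm{v'}\geq|\langle v',\psi\rangle|\geq|\langle v,\psi\rangle|-\frac{\eta^2}{12}
\geq\frac{11}{12}\,\eta .
$$
Hence
$\langle S\psi,\psi\rangle\geq(\frac{121}{144}-\frac1{12})\eta^2\geq\frac34\eta^2$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $\Pi$ be the spectral projection of $S$ for the interval $[\eta^2/4,1]$. It
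is a polynomial in $S$, so it lies in $\mathcal A_L$. From $S\leq\eta^2/4+\Pi$
and Lemma~\ref{positive} we get $\langle\Pi\psi,\psi\rangle\geq\eta^2/2$.

Put $M=\lceil6/\eta^2\rceil\leq W$. By \eqref{drift},
$\langle\Pi_s\psi,\psi\rangle\geq\eta^2/3$ for $0\leq s<M$. The sum of these $M$
projections equals $Z^*Z$, where $Z\phi=(\Pi_s\phi)_{0\leq s<M}$. It therefore
has the same norm as $ZZ^*$, which is the block matrix $(\Pi_s\Pi_{s'})$. This
gives
$$
\frac{\eta^2}3\leq\frac1M\Big\|\sum_{s=0}^{M-1}\Pi_s\Big\|
\leq\frac1M+\max_{0<s<M}\norm{\Pi\,\Pi_s}.
$$
So $\norm{\Pi\,\Pi_s}\geq\eta^2/6$ for some $0<s<6/\eta^2$, and
Lemma~\ref{uncertainty} yields
\begin{equation}\label{rank}
\tr\Pi\geq\e^{-C/\eta^2}\,|n|^{-d}\,D^{1/2}.
\end{equation}

On the other hand, $S^{2k}$ is the expectation of $T(nY)$ times a phase that
depends on $t_1,\dots,t_{2k}$. By \eqref{trace},
$$
\Big(\frac{\eta^2}4\Big)^{2k}\tr\Pi\leq\tr S^{2k}\leq D\;\PP(nY\in R).
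$$
Together with \eqref{rank} this proves the proposition. \qed

\section{Upper bounds for the number of exceptional forms}\label{sec:count}

We now sum $\PP(nY\in R_\Omega)$ over $\Omega$. The event $Y=0$ contributes for
every $\Omega$, but it is rare. Any other value of $Y$ contributes for very few
$\Omega$.

\begin{lem}\label{zero}
We have $\PP(Y=0)\leq(C_0k/W)^k$, where $C_0$ depends only on $A$.
\end{lem}

\begin{proof}
This is the classical moment bound for lacunary series (cf.\ \cite{Rud}). Let
$\lambda$ be an eigenvalue of $A$ with $|\lambda|>1$. The corresponding
embedding of $K$ sends $y_t$ to $\lambda^t-\lambda^{-t}$. For $t\geq1$ the
modulus of this number lies between $(1-|\lambda|^{-2})|\lambda|^t$ and
$2|\lambda|^t$. So there is an integer $\rho=\rho(A)$ such that the modulus at
least triples when $t$ increases by $\rho$. Consequently, for $t\geq1$ in a
fixed class modulo $\rho$, the $y_t$ satisfy no non-trivial linear relation with
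coefficients $0,\pm1$.

Fix any $n\neq0$. We have $\PP(Y=0)=\int_{\TT^{2d}}g^{2k}$, where
$$
g=\sum_tw(t)\,e_{ny_t}=\frac1W+\sum_{j=1}^\rho g_j,\qquad
g_j(x)=\sum_{\substack{t\geq1\\t\equiv j\bmod\rho}}2w(t)\cos(2\pi ny_tx).
$$
Apply the inequality $\e^{ab}\leq\cosh a+b\sinh a$, valid for $|b|\leq1$, to
each term of $g_j$ and expand the product. Only the constant term survives
integration. Since $\sum_{t\geq1}w(t)^2\leq1/(2W)$, we find for real $\sigma$
$$
\int\e^{\sigma g_j}\leq\prod_{t\geq1}\cosh(2\sigma w(t))\leq\e^{\sigma^2/W}.
$$
With $\sigma^2=kW$ this gives
$$
\int g_j^{2k}\leq\frac{(2k)!}{\sigma^{2k}}\int\cosh(\sigma g_j)
\leq\Big(\frac{4\e k}W\Big)^k .
$$
The triangle inequality in $L^{2k}$ finishes the proof.
\end{proof}

\begin{lem}\label{divisors}
Let $0<a<1/2$ and $X\geq3$. Suppose that $n\neq0$ and
$\max(|n|,k)\leq W\leq2(\log X)^{1+a}$. Then for each non-zero value of $Y$,
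$$
\#\{\Omega\in\VV_\ZZ:\ 0<\norm\Omega\leq X,\ nY\in R_\Omega\}\ll_aX^{3da}.
$$
\end{lem}

\begin{proof}
Let $\OO_K$ be the ring of integers of $K$, and fix $n_0\in\QQ^{2d}$ with
$\ZZ^{2d}\subset n_0\OO_K$. Write $n=n_0\nu$ and $\Omega=J\beta$. If
$nY\in R_\Omega=\ZZ^{2d}\beta$, then $\beta$ divides $\nu Y$ in $\OO_K$. All
conjugates of $\beta$ have modulus at most $X$, so the ideal $(\beta)$ has norm
at most $X^{2d}$.

The conjugates of $\nu Y$ are $O(|n|\,k\,\e^{CW})$. Hence $\nu Y$ has $O(W)$
prime ideal factors. At most $2d$ prime ideals have any given norm, so
$$
\sum_{\mathfrak p\mid\nu Y}(\Nm\mathfrak p)^{-a}\ll W^{1-a}\ll(\log X)^{1-a^2}.
$$
By Rankin's trick, the number of ideals of norm at most $X^{2d}$ which divide
$\nu Y$ is at most
$$
X^{2da}\prod_{\mathfrak p\mid\nu Y}\big(1-(\Nm\mathfrak p)^{-a}\big)^{-1}
\leq X^{2da}\exp\big(O_a((\log X)^{1-a^2})\big).
$$

Finally, the conjugates of $\beta$ have modulus between $X^{1-2d}$ and $X$. If
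two such $\beta$ generate the same ideal, their ratio is a unit whose
logarithmic embedding has size $O(\log X)$. There are $O((\log X)^{2d})$ such
units.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
Put $a=\epsilon/(13d)$, and fix $B\geq2d/a$ with $2^{B/2}\geq C_0$. Let $X$ be a
power of two, larger than a constant $X_0$ depending on $A$ and $\epsilon$. Call
$\eta$ {\em admissible} if it is a power of two with
$$
(\log X)^{-a/B}\leq\eta\leq\tfrac12 .
$$
For admissible $\eta$ we define $Y$ using the parameters
\begin{equation}\label{param}
W=\lceil\eta^{-B}\log X\rceil,\qquad
k=\Big\lceil\frac{a\log X}{\log(1/\eta)}\Big\rceil .
\end{equation}
They satisfy
$$
k\leq\log X,\qquad \frac6{\eta^2}\leq W\leq2(\log X)^{1+a},\qquad
\eta X^{-a}\leq\eta^k\leq X^{-a}.
$$

By Lemma~\ref{zero},
$$
\PP(Y=0)\leq(C_0\eta^B)^k\leq\eta^{Bk/2}\leq X^{-aB/2}\leq X^{-d}.
$$
There are $O(X^d)$ forms in $\VV_\ZZ$ of norm at most $X$. With
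Lemma~\ref{divisors} we conclude that for $0<|n|\leq\log X$,
\begin{equation}\label{sum}
\sum_{0<\norm\Omega\leq X}\PP(nY\in R_\Omega)\ll_\epsilon X^{3da}.
\end{equation}

We put a form $\Omega$ with $X/2<\norm\Omega\leq X$ into $\EE_\epsilon$ if
\begin{equation}\label{bad}
\PP(nY\in R_\Omega)\geq X^{-d/2-9a}
\end{equation}
for some admissible $\eta$ and some $n$ with $0<|n|\leq\log X$. We also put in
the finitely many forms with $\norm\Omega\leq X_0$. There are
$O((\log X)^{2d+1})$ pairs $(\eta,n)$. So by \eqref{sum} the range
$X/2<\norm\Omega\leq X$ contributes
$$
\ll_\epsilon(\log X)^{2d+1}X^{d/2+9a+3da}\ll_\epsilon X^{d/2+\epsilon}
$$
elements. Summing over dyadic ranges gives the stated bound for $\EE_\epsilon$.

Now let $\Omega\notin\EE_\epsilon$, with $X/2<\norm\Omega\leq X$. Let $\eta$ be
admissible and $0<|n|\leq\log X$. We have $D\leq X^d$,
$\eta^{-2}\leq(\log X)^{1/2}$ and
$$
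(\eta^2/4)^{2k}\geq\eta^{8k}\geq\eta^8X^{-8a}.
$$
Thus, if $X_0$ is large, the conclusion of Proposition~\ref{key} would imply
\eqref{bad}. Its hypothesis must therefore fail. As $W\leq2\eta^{-B}\log X$, this
shows that for every unit vector $\psi$
\begin{equation}\label{implication}
48\,\delta(\psi)\log X\leq\eta^{B+2}\quad\Longrightarrow\quad
|\langle T(n)\psi,\psi\rangle|<\eta .
\end{equation}
Given $\psi$, put
$$
\eta_0=\max\big\{(\log X)^{-a/B},\ (48\,\delta(\psi)\log X)^{1/(B+2)}\big\}.
$$
If $\eta_0\leq1/2$, we apply \eqref{implication} with the admissible $\eta$ in
$[\eta_0,2\eta_0)$. Otherwise we use the trivial bound. In either case, with
$\gamma=a/(B+2)$,
$$
|\langle T(n)\psi,\psi\rangle|\leq\min(1,2\eta_0)
\ll(\log X)^{-\gamma}+(\delta(\psi)\log X)^\gamma .
$$
Multiply by $|\widehat f(n)|$ and sum over $0<|n|\leq\log X$. The remaining
non-zero frequencies contribute
$\sum_{|n|>\log X}|\widehat f(n)|\ll_f1/\log X$. This proves
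Theorem~\ref{count}. \qed

\medskip
For $d=1$ the characteristic polynomial of a hyperbolic matrix is automatically
irreducible, and $\VV_\ZZ=\ZZ J$. So Corollary~\ref{cat} is a special case.

\subsection{Proof of Theorem \ref{main}}
Let $\mathcal Z_\epsilon$ be the set of $\omega\in\VV$ of norm one such that,
for some integer $r$, infinitely many points of $\EE_\epsilon$ lie within
distance $r$ of the ray $\RR_+\omega$. If $\Omega\neq0$ is such a point, then
$$
\Big\|\omega-\frac\Omega{\norm\Omega}\Big\|\leq\frac{2r}{\norm\Omega}.
$$
So $\omega$ lies in infinitely many balls of a family whose radii are
$2r/\norm\Omega$, $\Omega\in\EE_\epsilon$. By Theorem~\ref{count},
$$
\sum_{0\neq\Omega\in\EE_\epsilon}\norm\Omega^{-s}<\infty
\qquad\text{for }s>\frac d2+\epsilon .
$$
Taking the union over $r$, we see that $\mathcal Z_\epsilon$ has Hausdorff
dimension at most $d/2+\epsilon$. Hence
$\mathcal Z=\bigcap_\epsilon\mathcal Z_\epsilon$ has dimension at most $d/2$. For
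$d\geq3$ this is less than $d-1$, so the cone over $\mathcal Z$ has measure
zero.

Let $\omega\neq0$ lie outside this cone, and choose $\epsilon$ with
$\omega/\norm\omega\notin\mathcal Z_\epsilon$. Any approximants \eqref{approx}
stay at bounded distance from $\RR_+\omega$, and
$\norm{\Omega_N}\sim N\norm\omega$. Therefore $\Omega_N\notin\EE_\epsilon$ for
all large $N$. The assertions on eigenfunctions and on quasimodes now both
follow from Theorem~\ref{count}. \qed

\begin{remark}\label{four}
Let $d=2$. The number of $\Omega\in\EE_\epsilon$ of norm at most $X$ within
distance $r$ of a random ray has expectation $O(X^{\epsilon})$. Apply the
Borel--Cantelli lemma along powers of two. It shows that for almost every
$\omega$ and every $\epsilon>0$, \eqref{que} holds on $\TT^4$ after removing a
set of $N$ with $O(X^{2\epsilon})$ elements up to $X$.
\end{remark}

\section{Lower bounds}

We first show that the width in Theorem~\ref{main} is optimal. For hyperbolic
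surfaces the corresponding fact is due to Brooks \cite{Bro}.

\begin{thm}\label{lower1}
Let $\omega\in\VV$ be non-degenerate, let $\Omega_N$ satisfy \eqref{approx}, and
let $\kappa>0$. For all large $N$ there are unit vectors $\psi_N$ with
$\delta(\psi_N)\leq\kappa/\log N$, such that \eqref{que} fails for some $f$.
\end{thm}

For forms which are very well approximated by special lattice points, even exact
eigenfunctions fail to equidistribute.

\begin{thm}\label{lower2}
There is a dense $G_\delta$ set of non-degenerate $\omega\in\VV$ for which QUE
fails when $\Omega_N$ is a point of $\VV_\ZZ$ nearest to $N\omega$.
\end{thm}

Both proofs follow the idea of \cite{FND}, which is to average the evolution of
a wave packet placed at the fixed point $0$.

\subsection{Constructing wave packets}
Put $P_0=\lfloor\log N/(8\log\norm A)\rfloor$.

\begin{lem}\label{packet}
Suppose that $\Omega_N/N$ tends to a non-degenerate form. There are unit vectors
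$\phi\in\HH_N$ such that $\phi_t=U_N^t\phi$ satisfies, for each fixed $n$,
$$
\max_{0\leq t<P_0}\norm{T(n)\phi_t-\phi_t}\to0,\qquad N\to\infty .
$$
\end{lem}

\begin{proof}
We have $\norm{\Omega_N^{-1}}\ll1/N$, so the non-zero vectors of $R$ have length
$\gg N$. Let $H=\lfloor N^{1/2}\rfloor$. By \eqref{trace}, the $T(m)$ with
$m\in[1,H+1]^{2d}$ are orthogonal for the Hilbert--Schmidt inner product. Put
$G=\sum_{m\in[1,H]^{2d}}T(m)$, and let $m_1,\dots,m_{2d}$ be the standard basis
of $\ZZ^{2d}$. Multiplication by $T(m_i)$ shifts the box by one unit and
introduces phases $1+O(H/N)$. Hence
$$
\sum_i\norm{T(m_i)G-G}_{\rm HS}^2\ll\Big(\frac1H+\frac{H^2}{N^2}\Big)
\norm G_{\rm HS}^2\ll N^{-1/2}\norm G_{\rm HS}^2 .
$$
So some non-zero column of $G$, after normalization, is a vector $\phi$ with
$\norm{T(m_i)\phi-\phi}\ll N^{-1/4}$ for all $i$. By \eqref{weyl},
$$
\norm{T(m)\phi-\phi}\ll|m|N^{-1/4}+|m|^2N^{-1},\qquad m\in\ZZ^{2d}.
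$$
Take $m=nA^t$, which has length at most $|n|N^{1/8}$, and use \eqref{eg}.
\end{proof}

Fix $n\neq0$. For an integer $h\geq1$ we use the observable
$$
f_h=\Big|\frac1h\sum_{j=1}^he_{jn}\Big|^2,\qquad\int_{\TT^{2d}} f_h=\frac1h .
$$
Since $T(jn)=T(n)^j$, the operator $E=\Op_N(f_h)$ satisfies $0\leq E\leq1$. For
fixed $h$, Lemma~\ref{packet} gives
\begin{equation}\label{stay}
\langle E\phi_t,\phi_t\rangle=1-o(1),\qquad0\leq t<P_0 .
\end{equation}

\subsection{Proof of Theorem \ref{lower1}}
Fix an integer $l\geq2$, and put $P=lP_0$ and $h=32l$. For $|z|=1$ let
$$
\psi_z=\sum_tb(t)z^{-t}\phi_t,\qquad b(t)=\max(1-|t|/P,0).
$$
We average over $z$ in the unit circle. By Parseval's identity,
$\norm{\psi_z}^2$ has mean at most $P$, and $\norm{(U_N-z)\psi_z}^2$ has mean
$2/P$. By \eqref{stay} and positivity, $\langle E\psi_z,\psi_z\rangle$ has mean
at least $P_0/5$ for large $N$. So for some $z$,
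$$
\langle E\psi_z,\psi_z\rangle>\frac{P_0}{16P}\norm{\psi_z}^2
+\frac{PP_0}{32}\norm{(U_N-z)\psi_z}^2 .
$$
As $E\leq1$, the unit vector $\psi=\psi_z/\norm{\psi_z}$ satisfies
$$
\langle E\psi,\psi\rangle\geq\frac2h=2\int f_h,\qquad
\delta(\psi)\leq\frac{(32/l)^{1/2}}{P_0}.
$$
It remains to take $l$ large in terms of $\kappa$. \qed

\subsection{Forms with short period}
We say that $p\geq1$ is a {\em period} of $\Omega$ if
$\ZZ^{2d}(A^p-I)\subset R_\Omega$.

\begin{lem}\label{scalar}
If $p$ is a period of $\Omega$ and $q=|\det(A-I)|$, then $U^{pq}$ is a scalar in
every quantization of $(A,\Omega)$.
\end{lem}

\begin{proof}
Since $nA^p\equiv n\bmod R$, we have $U^{-p}T(n)U^p=\xi(n)T(n)$ for a character
$\xi$ of $\ZZ^{2d}$. Conjugating by $U$ gives $\xi(nA)=\xi(n)$. So $\xi$ is
trivial on a subgroup of index $q$, and $\xi^q=1$. Hence $U^{pq}$ commutes with
every $T(n)$.
\end{proof}

\begin{lem}\label{dense}
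There is $C_1=C_1(A)$ with the following property. Every non-empty open subset
of $\VV$ contains points $\Omega/N$, with $N$ an arbitrarily large integer, such
that $\Omega\in\VV_\ZZ$ has a period $p\leq C_1\log N$.
\end{lem}

\begin{proof}
We have $A^{2j}-I=A^jy_1u_j$. So if $\beta$ divides $u_j$ in $\OO$, then $2j$ is
a period of $J\beta$. Put $s_j=|\det u_j|^{1/(2d)}$. By hyperbolicity
$s_j\geq\e^{cj}$ for large $j$, where $c=c(A)>0$.

By Dirichlet's unit theorem, $\OO^\times$ is cocompact in the group of elements
of $F\otimes\RR$ of norm $\pm1$. Hence there are units $v_j\in\OO^\times$ such
that $v_ju_j/s_j$ stays in a compact set of invertible elements. Let $j$ run
through a subsequence of the factorials along which $v_ju_j/s_j$ tends to an
invertible limit $x$.

Let $\mathcal U\subset\VV$ be open and non-empty. The invertible
$\theta\in F\otimes\RR$ with $Jx\theta^{-1}\in\RR_+\mathcal U$ form a non-empty
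open cone. So we can find such a $\theta$ in $\OO$, and $\tau>0$ with
$\tau Jx\theta^{-1}\in\mathcal U$. The recursion for $u_t$ is reversible, so the
sequence $u_t$ is purely periodic modulo $\theta\OO$. As $u_0=0$, it follows that
$\theta$ divides $u_j$ for all large factorials $j$. Now put
$$
\Omega=J\,v_ju_j\theta^{-1},\qquad N=\lfloor s_j/\tau\rfloor .
$$
Then $\Omega/N\to\tau Jx\theta^{-1}$, and for large $j$ the form $\Omega$ has the
period $2j\leq(4/c)\log N$.
\end{proof}

\subsection{Proof of Theorem \ref{lower2}}
Let $\mathcal G_M$ be the set of non-degenerate $\omega$ such that
$\norm{N\omega-\Omega}<1/2$ for some integer $N\geq M$ and some
$\Omega\in\VV_\ZZ$ with a period at most $C_1\log N$. This set is open, and it is
dense by Lemma~\ref{dense}. So $\mathcal G=\bigcap_M\mathcal G_M$ is a dense
$G_\delta$.

Let $\omega\in\mathcal G$. Distinct points of $\VV_\ZZ$ are at distance at least
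one, so the form $\Omega$ above is the nearest point $\Omega_N$. By
Lemma~\ref{scalar}, for infinitely many $N$ some power $U_N^P$ with $P\ll\log N$
is a scalar $\zeta$. Passing to a multiple, we may assume that
$P_0\leq P\leq lP_0$, where the integer $l$ depends only on $A$. For each of the
$P$ solutions of $z^P=\zeta$, the vector
$$
\psi_z=\sum_{t=0}^{P-1}z^{-t}\phi_t
$$
satisfies $U_N\psi_z=z\psi_z$. Take $h=4l$. By orthogonality and \eqref{stay},
for large $N$,
$$
\sum_z\norm{\psi_z}^2=P^2,\qquad
\sum_z\langle E\psi_z,\psi_z\rangle
=P\sum_{t=0}^{P-1}\langle E\phi_t,\phi_t\rangle\geq\frac{PP_0}2 .
$$
So for infinitely many $N$ there is a normalized eigenfunction $\psi$ with
$$
\langle\Op_N(f_h)\psi,\psi\rangle\geq\frac1{2l}=2\int_{\TT^{2d}}f_h ,
$$
and QUE fails. \qed

\begin{thebibliography}{99}

\bibitem{AN}
N.\,Anantharaman and S.\,Nonnenmacher, Half-delocalization of eigenfunctions for
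the Laplacian on an Anosov manifold, {\em Ann. Inst. Fourier} {\bf 57} (2007)
2465--2523.

\bibitem{BS}
S.\,Bhakta and I.E.\,Shparlinski, On the equidistribution of eigenfunctions of
higher dimensional cat maps modulo prime powers, arXiv:2611.13720.

\bibitem{Bou}
J.\,Bourgain, A remark on quantum ergodicity for CAT maps, in {\em Geometric
aspects of functional analysis}, Lecture Notes in Math. {\bf 1910} (Springer,
2007) 89--98.

\bibitem{BDB}
A.\,Bouzouina and S.\,De Bi\`evre, Equipartition of the eigenfunctions of
quantized ergodic maps on the torus, {\em Comm. Math. Phys.} {\bf 178} (1996)
83--105.

\bibitem{BV}
E.\,Breuillard and P.P.\,Varj\'u, Cut-off phenomenon for the $ax+b$ Markov chain
over a finite field, {\em Probab. Theory Related Fields} {\bf 184} (2022)
85--113.

\bibitem{Bro}
S.\,Brooks, Logarithmic-scale quasimodes that do not equidistribute,
arXiv:1303.2484.

\bibitem{BL}
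S.\,Brooks and E.\,Lindenstrauss, Joint quasimodes, positive entropy, and quantum
unique ergodicity, {\em Invent. Math.} {\bf 198} (2014) 219--259.

\bibitem{CdV}
Y.\,Colin de Verdi\`ere, Ergodicit\'e et fonctions propres du laplacien,
{\em Comm. Math. Phys.} {\bf 102} (1985) 497--502.

\bibitem{DS}
D.L.\,Donoho and P.B.\,Stark, Uncertainty principles and signal recovery,
{\em SIAM J. Appl. Math.} {\bf 49} (1989) 906--931.

\bibitem{DJ}
S.\,Dyatlov and M.\,J\'ez\'equel, Semiclassical measures for higher dimensional
quantum cat maps, arXiv:2108.10463.

\bibitem{FND}
F.\,Faure, S.\,Nonnenmacher and S.\,De Bi\`evre, Scarred eigenstates for quantum
cat maps of minimal periods, {\em Comm. Math. Phys.} {\bf 239} (2003) 449--492.

\bibitem{HB}
J.H.\,Hannay and M.V.\,Berry, Quantization of linear maps on a torus: Fresnel
diffraction by a periodic grating, {\em Physica} D {\bf 1} (1980) 267--290.

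\bibitem{Kel}
D.\,Kelmer, Arithmetic quantum unique ergodicity for symplectic linear maps of
the multidimensional torus, {\em Ann. of Math.} {\bf 171} (2010) 815--879.

\bibitem{Kim}
E.\,Kim, Characterizing the support of semiclassical measures for
higher-dimensional cat maps, with an appendix by T.C.\,Anderson and
R.J.\,Lemke Oliver, arXiv:2410.13449.

\bibitem{KORS}
P.\,Kurlberg, A.\,Ostafe, Z.\,Rudnick and I.E.\,Shparlinski, On quantum
ergodicity for higher dimensional cat maps, arXiv:2411.05997.

\bibitem{KR00}
P.\,Kurlberg and Z.\,Rudnick, Hecke theory and equidistribution for the
quantization of linear maps of the torus, {\em Duke Math. J.} {\bf 103} (2000)
47--77.

\bibitem{KR01}
P.\,Kurlberg and Z.\,Rudnick, On quantum ergodicity for linear maps of the torus,
{\em Comm. Math. Phys.} {\bf 222} (2001) 201--227.

\bibitem{Lin}
E.\,Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity,
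{\em Ann. of Math.} {\bf 163} (2006) 165--219.

\bibitem{MR}
J.\,Marklof and Z.\,Rudnick, Quantum unique ergodicity for parabolic maps,
{\em Geom. Funct. Anal.} {\bf 10} (2000) 1554--1578.

\bibitem{NT}
H.\,Narnhofer and W.\,Thirring, $C^*$-dynamical systems that are asymptotically
highly anticommutative, {\em Lett. Math. Phys.} {\bf 35} (1995) 145--154.

\bibitem{Riv}
G.\,Rivi\`ere, Entropy of quantum limits for symplectic linear maps of the
multidimensional torus, arXiv:1003.5061.

\bibitem{Ros}
L.\,Rosenzweig, Quantum unique ergodicity for maps on the torus,
arXiv:math-ph/0501044.

\bibitem{Rud}
W.\,Rudin, Trigonometric series with gaps, {\em J. Math. Mech.} {\bf 9} (1960)
203--227.

\bibitem{RS}
Z.\,Rudnick and P.\,Sarnak, The behaviour of eigenstates of arithmetic hyperbolic
manifolds, {\em Comm. Math. Phys.} {\bf 161} (1994) 195--213.

\bibitem{Sch}
A.I.\,Schnirelman, Ergodic properties of eigenfunctions, {\em Uspehi Mat. Nauk}
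{\bf 29} (1974) 181--182.

\bibitem{Zel}
S.\,Zelditch, Uniform distribution of eigenfunctions on compact hyperbolic
surfaces, {\em Duke Math. J.} {\bf 55} (1987) 919--941.

\end{thebibliography}
\end{document}
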